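# Unconditional thermalization in infinite quantum spin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Doyon proved that an infinite quantum lattice system relaxes to a generalized Gibbs ensemble, provided that its correlations cluster uniformly in time and its dynamical susceptibilities converge. We construct translation-invariant Hamiltonians for which thermalization, ordinary or generalized, holds with no hypothesis on the long-time dynamics. They exist in every dimension, their interactions decay faster than any prescribed function, and they lie arbitrarily close to any classical finite-range Hamiltonian. Without prescribed extra charges, every non-stationary ergodic initial state approaches the Gibbs states of the same energy, outside a set of times of density zero.

## 1. Introduction

### Setting

Fix $d\ge1$ and a finite set $S\supset\{0,1\}$. Each site of $\mathbb Z^d$ carries the space $\mathbb C^S$, and lattice distances are in the sup norm. Write $\mathfrak A_X$ for the observables in $X$, $\mathfrak A$ for the quasi-local algebra, $A_x$ for the translate of $A$, and $\bar A_\Lambda=|\Lambda|^{-1}\sum_{x\in\Lambda}A_x$.

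Let $\mathcal S$ be the set of translation-invariant states, with the weak* topology. Its extreme points are called *ergodic*. The entropy per site is $s(\nu)$.

A *classical observable* is a real local function of $\sigma\in S^{\mathbb Z^d}$, viewed as a diagonal operator. It is *rational* if its values are rational.

For a weight $F:\mathbb N_0\to[1,\infty)$ and $h=h^*\in\mathfrak A$, put
$$\|h\|_F=\inf\Big\{\sum_R F(R)\|h^{(R)}\| : h=\sum_R h^{(R)},\ h^{(R)}\in\mathfrak A_{[-R,R]^d}\Big\}.$$
Enlarging $F$ only strengthens our results, so we assume $F(R)\ge\exp((2R+1)^{d+1})$. If $\|h\|_F<\infty$, the Hamiltonian $H=\sum_xh_x$ generates a dynamics $\tau^h$. Its generator is $\mathcal L_hA=i\sum_x[h_x,A]$, and the local observables form a core [15, Thm 6.2.4].

For a tuple $\mathbf h$ of such densities, define
$$\mathcal R(\mathbf h)=\{\nu(\mathbf h):\nu\in\mathcal S\},\qquad s_{\mathbf h}(\mathbf e)=\max\{s(\nu):\nu\in\mathcal S,\ \nu(\mathbf h)=\mathbf e\}.$$
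Let $\mathcal E(\mathbf h,\mathbf e)$ be the set of maximizers. We call them *ensembles for $\mathbf h$*.

If $\mathbf e$ is interior to $\mathcal R(\mathbf h)$, the concave function $s_{\mathbf h}$ has a supergradient $\boldsymbol\beta$ at $\mathbf e$. Then $\mathcal E(\mathbf h,\mathbf e)$ consists of the translation-invariant KMS states of $\boldsymbol\beta\cdot\mathbf h$ with $\nu(\mathbf h)=\mathbf e$. These are the generalized Gibbs ensembles (GGEs) $e^{-\sum\beta_iQ_i}/Z$. There is exactly one if $d=1$ or $\boldsymbol\beta$ is small. See [15, §6.2] and [3, §2.1].

### Previous results

Doyon [1, Thm 6.6] considers a finite-range dynamics and a *pseudolocal* initial state, which is the endpoint of a suitable path $(\omega_s)$ of clustering states. He proves convergence to a weak GGE, in his sense, under two hypotheses:

- **(a)** the states $\omega_s\circ\tau_t$ cluster uniformly in $s$ and $t\ge0$;
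- **(b)** all dynamical susceptibilities along the path converge as $t\to\infty$.

To obtain a Gibbs state [1, Cor. 6.7], he also assumes a high-temperature initial state, analyticity of the limiting path, and the absence of further pseudolocal charges.

Later general results are also conditional. Buča [2] allows time-dependent ensembles, assuming that clustering persists. Jakšić, Pillet and Tauber [3] study the problem through limits of time averages. Jakšić, Pillet and Szczepanek [4] show that these limits are thermal if each is an equilibrium state of some finite-range interaction and the energy is the only finite-range constant of motion.

The unconditional infinite-volume results I know concern two kinds of system. Free and classical Hamiltonians [5, 6] retain infinitely many conserved quantities. Discrete-time dynamics such as Clifford automata [7] relax to infinite temperature.

In finite volume, with $t\to\infty$ taken first, typical initial states thermalize under a non-resonance assumption [8, 9]. Thermalization is also known after nonlocal random perturbations [10, 11].

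### New results

Say that $\nu_t\to\mathcal E$ *in density* if, for every neighbourhood $\mathcal U$ of $\mathcal E$,
$$T^{-1}\,\mathrm{Leb}\{t\in[0,T]:\nu_t\notin\mathcal U\}\to0 .$$

**Theorem 1.** *Let $g$ be a classical observable and let $c_1,\dots,c_m$, $m\ge0$, be rational classical observables. For every $F$ and every $\varepsilon>0$ there is $h$ with $\|h-g\|_F<\varepsilon$ such that $\tau=\tau^h$ and $\mathbf h=(h,c_1,\dots,c_m)$ satisfy the following.*

1. *$\tau$ commutes with each $\tau^{c_i}$, and $\nu(\tau_t\mathbf h)=\nu(\mathbf h)$ for all $\nu\in\mathcal S$.*
2. *Let $\omega$ be ergodic, with $\mathbf e=\omega(\mathbf h)$ interior to $\mathcal R(\mathbf h)$. If $\omega$ is not stationary, or if $s(\omega)>0$, then $\omega\circ\tau_t\to\mathcal E(\mathbf h,\mathbf e)$ in density.*

If $\mathcal R(g,c_1,\dots,c_m)$ has interior points, so does $\mathcal R(\mathbf h)$ for small $\varepsilon$, by Lemma 3. For example, $g$ may be the Ising energy density.

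A state of extremal energy density is a ground state of $\pm H$ [15, Thm 6.2.58], hence stationary. The case $m=0$ therefore reads as follows.

**Corollary 2.** *For $m=0$, every non-stationary ergodic state $\omega$ converges in density to the set of KMS states of $H$ with the same energy density. In $d=1$ there is thus a $\beta\in\mathbb R$, fixed by the energy, whose unique KMS state $\omega_\beta$ satisfies*
$$\frac1T\int_0^T|\omega(\tau_tA)-\omega_\beta(A)|\,dt\to0\qquad(A\in\mathfrak A).$$
*In every dimension, a stationary ergodic state of positive entropy is a KMS state or a ground state of $\pm H$.*

Compared with [1], all the dynamical hypotheses are removed and there is no restriction on temperature. The initial state need only be ergodic. This covers pseudolocal states, pure product states, and critical states with infinite susceptibilities. To my knowledge, these are the first translation-invariant short-range Hamiltonians proved to thermalize in infinite volume.

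**Limitations.** The Hamiltonians are specially constructed and are not of strictly finite range. No rate is obtained, and nothing is claimed for generic Hamiltonians. For these examples, convergence in density cannot be improved to ordinary convergence (see the end of §5).

For arbitrary finite-range Hamiltonians, §6 weakens (a) and (b). It also shows that (a) forces the initial and final energy variances to agree, which is a severe restriction.

**Method.** We adapt the approximation-by-conjugation method of Anosov and Katok [12]. Each approximant is classical, with rational energies, in a locally rotated basis. Its degeneracy lets us rotate the basis again, mixing each non-thermal block with many thermal blocks of exactly the same charges. An arbitrarily small perturbation, diagonal in the new basis, then dephases these superpositions. The blocks are located by marker techniques from symbolic dynamics [13, 14].

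## 2. Preliminaries

Let $\Delta$ be the conditional expectation onto the diagonal operators. It does not decrease entropy. *Classical states*, those with $\rho=\rho\circ\Delta$, are identified with shift-invariant measures. For a local event, $\nu(\text{event})$ is the expectation of its diagonal projection. We write $\|\cdot\|_W$ for the norm of a functional restricted to $\mathfrak A_W$.

For a word $w\in S^Q$ on a cube $Q$, let $\rho_w$ be the classical state obtained by repeating $w$ periodically and averaging over translations.

We use three standard facts.

- **(F1)** [15] The function $s$ is affine and upper semicontinuous on $\mathcal S$. If $\omega$ is ergodic and $A=A^*$, then $\omega((\bar A_\Lambda-\omega(A))^2)\to0$ along growing cubes.
- **(F2)** Quantum Shannon–McMillan theorem [16]. Let $\omega$ be ergodic and $0<a<1$. The least rank of a projection $P\in\mathfrak A_\Lambda$ with $\omega(P)\ge a$ is $e^{(s(\omega)+o(1))|\Lambda|}$.
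- **(F3)** Large deviations [17, §15.5]. Let $\mathcal F$ be a set of classical states and $n_Q=\#\{w\in S^Q:\rho_w\in\mathcal F\}$. If $\mathcal F$ is closed, $\limsup|Q|^{-1}\log n_Q\le\sup_{\mathcal F}s$. If $\mathcal F$ is relatively open, $\liminf|Q|^{-1}\log n_Q\ge\sup_{\mathcal F}s$.

A *quantum cellular automaton* (QCA) is an automorphism $\alpha$ that commutes with translations and such that $\alpha^{\pm1}$ enlarge supports by a bounded distance. It satisfies $s(\nu\circ\alpha)=s(\nu)$. Indeed, $\alpha(\mathfrak A_\Lambda)$ is a tensor factor of the algebra of a slightly larger cube, and the complementary factor has dimension $e^{o(|\Lambda|)}$.

Write $A\sim B$ if $\|\bar A_\Lambda-\bar B_\Lambda\|\to0$. QCAs preserve this relation, and it implies $\nu(A)=\nu(B)$ on $\mathcal S$.

**Lemma 3 (stability).** *Let $\mathbf h_n\to\mathbf h$ in norm and let $\mathbf e$ be interior to $\mathcal R(\mathbf h)$. Then a fixed ball around $\mathbf e$ lies in $\mathcal R(\mathbf h_n)$ for large $n$. Suppose $a_n\to0$ and $\gamma_n$ is a convex combination of states in $\bigcup_{|\mathbf e'-\mathbf e|\le a_n}\mathcal E(\mathbf h_n,\mathbf e')$. Then every limit point of $\gamma_n$ lies in $\mathcal E(\mathbf h,\mathbf e)$.*

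*Proof.* The support functions of the convex sets $\mathcal R(\mathbf h_n)$ converge uniformly on the unit sphere. This gives the ball.

Take $\nu\in\mathcal E(\mathbf h,\mathbf e)$ and any $\mathbf e_n\to\mathbf e$. We can write $\mathbf e_n=(1-\lambda_n)\nu(\mathbf h_n)+\lambda_n\mathbf f_n$ with $\mathbf f_n$ in the ball and $0\le\lambda_n\to0$. By concavity, $s_{\mathbf h_n}(\mathbf e_n)\ge(1-\lambda_n)s(\nu)$. Hence $\liminf s(\gamma_n)\ge s_{\mathbf h}(\mathbf e)$. Since also $\gamma_n(\mathbf h)\to\mathbf e$, (F1) gives the claim. ∎

The next proof uses a counting observation familiar from the theory of indistinguishable asymptotic pairs [18].

**Lemma 4 (dephasing).** *Let $g$ be rational classical, $W$ a cube and $\delta>0$. There is a cube $B$, and there are rational classical $v\in\mathfrak A_B$ of arbitrarily small norm, such that every $\tau^{g+v}$-stationary $\nu\in\mathcal S$ satisfies $\|\nu-\nu\circ\Delta\|_W\le\delta$.*

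*Proof.* Fix a large cube $B$. Let $X$ be a cube containing every translate of $B$ or of $\operatorname{supp}g$ that meets $B$. For $\sigma\in S^X$ and $p\in S^B$, let $n_p(\sigma)$ count the translates of $B$ that meet $B$ and on which $\sigma$ reads $p$.

Write $\sigma\approx\sigma'$ if the two agree off $B$ and $n_p(\sigma)=n_p(\sigma')$ for all $p$. In that case $\sigma'|_B$ is one of the patterns counted in $\sigma$. So each equivalence class has at most $2^d|B|$ elements.

If $\sigma,\sigma'$ agree off $B$, then $|\sigma'\rangle\langle\sigma|$ is an eigenvector of $\tau^{g+v}$. Its frequency is a constant independent of $v$ plus
$$\sum_pv(p)\,\big(n_p(\sigma')-n_p(\sigma)\big).$$
Choose $v$ rational, as small as desired, and off finitely many affine hyperplanes, so that this frequency is nonzero unless $\sigma\approx\sigma'$.

A stationary $\nu$ vanishes on the matrix units with nonzero frequency. For the others, $|\nu(|\sigma'\rangle\langle\sigma|)|\le\frac12(\nu(\sigma)+\nu(\sigma'))$. Therefore
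$$|\nu(Y)|\le2^d|B|\max_{p,p'}|Y_{p'p}|\qquad(Y\in\mathfrak A_B).\tag{1}$$

Let $E=|u'\rangle\langle u|$ with $u\ne u'\in S^W$. Let $z,z'$ range over the $k$ translations that place $W$ inside $B$. Then
$$k^2|\nu(E)|^2\le\sum_{z,z'}\nu(E_z^*E_{z'}).$$
At most $2^d|W|k$ pairs have overlapping supports. Let $Y$ be the sum over the other pairs. Its matrix entries are at most $2$, because the set of changed sites determines $\{z,z'\}$ through its lexicographically first and last points. By (1),
$$|\nu(E)|^2\le k^{-2}\big(2^d|W|k+2^{d+1}|B|\big).$$
This tends to $0$ as $B$ grows, and there are only finitely many $E$. ∎

**Lemma 5 (small sets of configurations).** *Given a cube $W$ and $\delta>0$, there is $\eta>0$ such that the following holds for all large cubes $\Lambda$. If $P\in\mathfrak A_\Lambda$ is a diagonal projection of rank at most $e^{\eta|\Lambda|}$, and $A=A^*\in\mathfrak A_W$ has $\Delta A=0$, then $\|\bar A_\Lambda P\|\le\delta\|A\|$.*

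*Proof.* Let $\|A\|=1$ and $a=\delta/(2|W|)$. Discard the $o(|\Lambda|)$ terms $A_x$ not supported in $\Lambda$. Split the rest into $|W|$ sums $Y$, each made of terms with disjoint supports.

In a basis state $|\sigma\rangle$, the terms of $Y$ are independent, centred and bounded by $1$. Let $\Pi$ be the spectral projection for $|Y|>a|\Lambda|$. By Hoeffding's inequality,
$$\|\Pi P\|^2\le\operatorname{Tr}(P\Pi P)\le2e^{(\eta-a^2/2)|\Lambda|}.$$
With $\eta=a^2/4$ we get $\|YP\|\le(a+o(1))|\Lambda|$. Now add the $|W|$ sums. ∎

**Lemma 6 (markers).** *Given a cube $D$ and $\delta>0$, there is $L$ with the following property. For every cube $\Lambda$ there is a local, translation-equivariant rule $\xi\mapsto M(\xi)\subset\mathbb Z^d$ such that the cubes $x+D$, $x\in M(\xi)$, are disjoint, and every shift-invariant measure $\mu$ satisfies*
$$\mu\big(0\notin M(\xi)+D\big)\le\delta+\mu(\mathrm{Per}).$$
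*Here $\mathrm{Per}$ is the event that, for some $0<|v|\le L$, we have $\xi_{x+v}=\xi_x$ for all $x\in\Lambda$.*

*Proof.* Label each site $x$ by the pattern $\xi|_{x+\Lambda}$. Call $x$ *good* if no other site within distance $L$ has the same label. The origin is good exactly when $\xi\notin\mathrm{Per}$.

Go through the finitely many labels in a fixed order. At each step, select the good sites with that label that are not within distance $L$ of an earlier selected site. Selected sites are more than $L$ apart, so their density is at most $L^{-d}$. The cubes $C_y=y+[-L,L]^d$, for selected $y$, cover all good sites.

For each selected $y$, tile $\mathbb Z^d$ by the grid of translates of $D$ that contains $y+D$. Keep those tiles that lie in $C_y$ and miss $C_{y'}$ for every lexicographically smaller selected $y'$. The kept tiles are disjoint, and they define $M$.

Let $x$ be an uncovered good site, and let $y$ be the smallest selected site with $x\in C_y$. The tile of $y$ containing $x$ was not kept. So $x$ is within distance $\operatorname{diam}D$ of the boundary of $C_y$ or of some $C_{y'}$. This has probability $O(1/L)$, uniformly in $\mu$ and $\Lambda$. ∎

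## 3. A thermal code

In this section and the next, fix the following data:

- a tuple $\mathbf g$ of rational classical observables supported in $[-r,r]^d$;
- a compact subset $J$, possibly empty, of the interior of $\mathcal R(\mathbf g)$;
- a cube $W\ni0$ and a number $\delta\in(0,1]$.

Choose integers $K,k$ with $3K^{-1/2}\le\delta$ and $3|S|^{2|W|}k^{-d/2}\le\delta$.

Call a classical state $\rho$ *nearly thermal* if some ensemble $\gamma$ for $\mathbf g$ satisfies
$$\|\rho-\gamma\|_W<\delta,\qquad|\rho(\mathbf g)-\gamma(\mathbf g)|<\delta.$$
This is an open condition. Call a word $w$ *thermal* if $\rho_w$ is nearly thermal, and fix a corresponding ensemble $\gamma_w$.

Let $Q=[0,\ell)^d$ and $Q^+=[-2r,\ell+2r)^d$. The *core* of $b\in S^{Q^+}$ is $b|_Q$. The *charge* of $b$ is the sum of $\mathbf g_x(b)$ over all $x$ with $x+[-r,r]^d\subset Q^+$. It equals $|Q|\rho_{b|_Q}(\mathbf g)+o(|Q|)$, uniformly in $b$.

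Call $b$ a *source* if its core is not thermal and $\rho_{b|_Q}(\mathbf g)\in J$.

**Lemma 7.** *For all large $\ell$ there are thermal words $w(b,j)\in S^Q$, indexed by sources $b$ and $1\le j<K$, with the following properties. We call them code words.*

- **(C1)** *Replacing the core of $b$ by $w(b,j)$ does not change its charge.*
- **(C2)** *Occurrences of code words at different positions in a configuration are disjoint.*
- **(C3)** *Let $|v|\le k$. Unless $v=0$ and $(b,j)=(b',j')$, the word $w(b,j)$ and the $v$-translate of $w(b',j')$ differ at more than $2|W|$ sites of $Q\cap(Q+v)$.*

*Proof.* **Frames.** Let $a=\lfloor\sqrt\ell\rfloor$. On $[0,\ell)$, put $t(i)=1$ for $i<a$. Put $t(i)=0$ if $i$ is a positive multiple of $a$ or $i=\ell-1$. Leave $t$ undefined elsewhere.

Let $\Gamma\subset Q$ be the set of sites having a coordinate at which $t$ is defined. Then $|\Gamma|=o(|Q|)$. A word is *framed* if it reads $t(z_i)$ at each $z\in\Gamma$, where $z_i$ is the first such coordinate.

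Framed words cannot overlap. Suppose they did, at positions $0$ and $v\ne0$. We may assume that the first nonzero coordinate $v_i$ is positive. Choose $z$ in the overlap such that $t$ is undefined at $z_1,\dots,z_{i-1}$, and such that $t(z_i)=0$ and $0\le z_i-v_i<a$. Then one word reads $0$ at $z$ and the other reads $1$, a contradiction.

We choose framed code words greedily, subject to thermality, (C1) and (C3). Suppose this gets stuck for infinitely many $\ell$, at a source $b=b_\ell$. Pass to a subsequence with $\rho_{b|_Q}(\mathbf g)\to\mathbf e\in J$, and put $s_*=s_{\mathbf g}(\mathbf e)$. Since $\mathbf e$ is interior, some state with charges $\mathbf e$ contains the tracial state with positive weight. Hence $s_*>0$.

Call a framed word a *candidate* if it satisfies (C1) for $b$.

**There are at least $e^{(s_*-o(1))|Q|}$ candidates.** A word $u$ on a cube $C$ is *padded* if it vanishes within distance $2r$ of the complement of $C$. For any $\nu\in\mathcal S$, pad a $\nu$-random word on $C$. The mean of $\rho_u(\mathbf g)$ is then $\nu(\mathbf g)+o(1)$ as $C$ grows, uniformly in $\nu$. So we can fix $C$ such that the convex hull of the vectors $\rho_u(\mathbf g)$, for padded $u$, contains a ball of radius $a_0>0$ about $\mathbf e$.

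Fix $\theta\in(0,1)$, and let $Q'\subset Q$ be a cube of side $\lfloor(1-\theta)\ell\rfloor$. The set $\mathcal E(\mathbf g,\mathbf e)$ contains a classical state. By (F3), at least $e^{(s_*-o(1))|Q'|}$ words $w'$ on $Q'$ satisfy $|\rho_{w'}(\mathbf g)-\mathbf e|<\theta a_0/2$. From each such $w'$, build a new core for $b$ as follows.

1. Write $w'$ on $Q'$, and then write the frame on $\Gamma$.
2. In $Q\setminus(Q'\cup\Gamma)$, write $n_0$ disjoint copies of every pattern on $[-2r,2r]^d$. The constant $n_0$ is specified below.
3. Fill what remains, up to $o(|Q|)$ sites, with disjoint translates of $C$ carrying padded words $u_1,\dots,u_n$.
4. Write $0$ on the leftover sites.

The resulting charge is
$$|Q'|\rho_{w'}(\mathbf g)+|C|\sum_i\rho_{u_i}(\mathbf g)+o(|Q|).$$
Because of the padding, the last term does not depend on the $u_i$.

The value of $n^{-1}\sum_i\rho_{u_i}(\mathbf g)$ that would give exactly the charge of $b$ is within $a_0/2+o(1)$ of $\mathbf e$. It therefore lies in the convex hull above. Rounding the convex weights to multiples of $1/n$, we match the charge of $b$ up to an error bounded in terms of $C$ and $\mathbf g$ alone.

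This error belongs to the group generated by the charge changes caused by single-site changes. That group is generated by finitely many rational vectors, so it is discrete. Hence only finitely many errors are possible, and each is a sum of at most $n_0=n_0(C,\mathbf g)$ single-site charge changes. We remove the error by changing the centres of suitable patterns written in item 2.

The resulting candidate determines $w'$ off $\Gamma$. Letting $\theta\to0$ proves the lower bound.

**Few candidates are excluded.** Let $\mathcal F_\zeta$ be the compact set of classical states that are not nearly thermal and satisfy $|\rho(\mathbf g)-\mathbf e|\le\zeta$. The set $\mathcal F_0$ contains no ensemble. By upper semicontinuity, there are $\zeta>0$ and $s'\in(0,s_*)$ with $\sup_{\mathcal F_\zeta}s<s'$. By (F3), for large $\ell$,
$$\#\{w\in S^Q\text{ not thermal}:|\rho_w(\mathbf g)-\mathbf e|\le\zeta\}\le e^{s'|Q|}.\tag{2}$$
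All candidates have $\rho_w(\mathbf g)=\mathbf e+o(1)$, so (2) bounds the number of non-thermal candidates.

An earlier code word excludes $e^{o(|Q|)}$ words through (C3). It can exclude a candidate only if its own charge density, and hence that of its source, is $\mathbf e+o(1)$. By (2), there are at most $K|S|^{|Q^+\setminus Q|}e^{s'|Q|}$ such code words.

Finally, consider a word that violates (C3) against its own $v$-translate. It is determined by $v$, its values on $Q\setminus(Q+v)$, and the positions and values of at most $2|W|$ exceptions. There are $e^{o(|Q|)}$ such words.

In total, at most $e^{(s'+o(1))|Q|}$ candidates are excluded. Since $s'<s_*$, some candidate survives, a contradiction. ∎

## 4. One change of basis

Apply Lemma 6 with $D=Q^+$ and a large cube $\Lambda$ that is tiled by translates of $Q$.

For a source $b$, put $b^0=b$. For $1\le j<K$, let $b^j$ be $b$ with its core replaced by $w(b,j)$. The word $b^j$ determines $b$ and $j$, because code words are distinct and thermal, while cores of sources are not thermal.

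Below, an *occurrence* is an occurrence of a code word. Let $\pi\sigma$ be the configuration obtained from $\sigma$ by replacing every occurrence by the core of its source. By (C2), $\pi$ is a well-defined local map.

Call a site $x$ *active* in $\sigma$, with source $b$ and index $j$, if:

- **(A1)** $x\in M(\pi\sigma)$;
- **(A2)** $\sigma$ reads $b^j$ on $x+Q^+$;
- **(A3)** the cube $x+Q^+$ meets no occurrence in $\pi\sigma$, and no occurrence in $\sigma$ at a position other than $x$.

A *switch* at an active site $x$ replaces $b^j$ by some $b^{j'}$.

**Lemma 8.** *A switch at $x$ preserves $\pi\sigma$, the active sites, their sources, and all indices except the one at $x$.*

*Proof.* Let $\sigma'$ be the new configuration. By (A3), the occurrences in $\sigma$ at positions other than $x$ persist in $\sigma'$. Call them *expected*, together with the occurrence at $x$ if $j'\ne0$. Outside the expected occurrences, $\sigma'=\pi\sigma$.

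An unexpected occurrence in $\sigma'$ would have to meet $x+Q$. By (C2) it would miss all expected occurrences, so it would also be an occurrence in $\pi\sigma$. This contradicts (A3).

Hence $\pi\sigma'=\pi\sigma$, and $x$ stays active. For any other $y\in M(\pi\sigma)$, the cube $y+Q^+$ misses $x+Q^+$. So (A2) and (A3) at $y$ are unaffected. ∎

Define a local unitary $U_x$ on basis vectors. If $x$ is inactive, $U_x$ acts as the identity. If $x$ is active, it applies the discrete Fourier transform to the index $j\in\{0,\dots,K-1\}$. By Lemma 8, the $U_x$ are well defined and commute. They define a QCA
$$\varphi(A)=UAU^*,\qquad U=\prod_xU_x,$$
where, for local $A$, the product is over any sufficiently large finite set.

By (C1), $U_x$ is fixed by the dynamics of every component of $\mathbf g$. So $\varphi$ commutes with these dynamics. For a cube $X$, the unitary $U_x$ commutes with $\sum_{y\in X}\mathbf g_y$ unless $x$ is within a fixed distance of the boundary of $X$. Hence $\varphi(\mathbf g)\sim\mathbf g$.

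Put $\Delta'=\varphi\Delta\varphi^{-1}$. Classical observables that are invariant under switches commute with all $U_x$, so they are fixed by $\varphi$ and by $\Delta'$.

Let $P\in\mathfrak A_\Lambda$ project onto the patterns $\sigma|_\Lambda$ with $\pi\sigma\in\mathrm{Per}$. For $\nu\in\mathcal S$ and nonempty $I\subset J$, define
$$\kappa(\nu)=|Q|\,\nu(\text{occurrence at }0)\in[0,1],$$
$$\Theta=\delta+\kappa(\nu)+\nu(P)+\nu\big(\exists x\in-Q:\ \rho_{\sigma|_{x+Q}}(\mathbf g)\notin I\big).$$
Let $\mathcal K(I)$ be the convex hull of the ensembles $\gamma$ for $\mathbf g$ with $\operatorname{dist}(\gamma(\mathbf g),I)\le2\delta$.

**Proposition 9.** *Let $\eta>0$. If $\ell$ is large enough, and then $\Lambda$ is large enough, $P$ has rank at most $e^{\eta|\Lambda|}$ and the following hold for every $\nu\in\mathcal S$. Each inequality holds simultaneously for all $A\in\mathfrak A_W$ with $0\le A\le1$, and $C_d$ depends only on $d$.*

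1. *Some convex combination $\gamma$ of ensembles for $\mathbf g$ satisfies $\kappa(\nu)\gamma(A)\le\nu(A)+3\delta$.*
2. *For each $I$, some $\gamma'\in\mathcal K(I)$ satisfies $\nu(\Delta'A)\le\gamma'(A)+C_d\Theta$.*
3. *For each $I$ and each $\nu'\in\mathcal S$ with $\nu'\circ\Delta'=\nu\circ\Delta'$, some $\gamma''\in\mathcal K(I)$ satisfies*
$$\nu'(\Delta A)\le\nu(\Delta A)+\gamma''(A)+C_d\Theta.$$

*Proof.* Let $Q^\circ=\{z:z+W\subset Q\}$. Take $\ell$ larger than $4r$ and the side of $W$. Take it also so large that $|Q^+\setminus Q^\circ|\le\delta|Q|$, and that $|\rho_{w(b,j)}(\mathbf g)-\rho_{b|_Q}(\mathbf g)|\le\delta$ for all code words. Every thermal word $w$ then satisfies
$$\Big||Q|^{-1}\sum_{z\in Q^\circ}\langle w|A_z|w\rangle-\gamma_w(A)\Big|\le2\delta.\tag{3}$$

**Rank.** The pattern $\sigma|_\Lambda$ is determined by three data: $(\pi\sigma)|_\Lambda$, the values of $\sigma$ within distance $\ell$ of the boundary of $\Lambda$, and the occurrences contained in $\Lambda$. If $\pi\sigma\in\mathrm{Per}$, the first two have $e^{o(|\Lambda|)}$ possibilities, since $L$ does not depend on $\Lambda$.

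Each tile of $\Lambda$ contains at most one position of an occurrence. The core of that occurrence's source can be read from $\pi\sigma$. So each tile contributes at most $1+|Q|K|S|^{|Q^+\setminus Q|}$ possibilities. For large $\ell$ this is at most $e^{\eta|Q|/2}$.

**Part 1.** Let $N$ be the event that $W$ lies inside an occurrence, and let $E=|u'\rangle\langle u|$ with $u\ne u'\in S^W$. Then $EN=N'EN$, where $N'$ is the event that $\sigma|_W=u'$ and writing $u$ on $W$ gives a configuration in $N$.

For $z\in Q^\circ$, let $\mathcal C_z$ consist of the words obtained from code words that read $u$ on $z+W$ by writing $u'$ there. By (C3), a word in $\mathcal C_z$ determines the original code word, and hence $z$. So the sets $\mathcal C_z$ are disjoint. Also by (C3), the positions where a configuration reads a word of $\bigcup_z\mathcal C_z$ are more than $k$ apart. Translation invariance gives
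$$\nu(N')\le\sum_{z}\nu(\sigma|_Q\in\mathcal C_z)\le k^{-d}.$$
By Cauchy–Schwarz, $|\nu(YEN)|\le k^{-d/2}$ for every diagonal projection $Y$.

Now write
$$\nu(A)=\nu(N^\perp AN^\perp)+\nu(NAN)+2\operatorname{Re}\nu(N^\perp AN).$$
Drop the first term, and expand $A-\Delta A$ in matrix units in the other two. This gives $\nu(A)\ge\nu(N\Delta A)-\delta$. By (3),
$$\nu(N\Delta A)\ge\sum_{w\text{ code word}}|Q|\,\nu(\sigma|_Q=w)\,\gamma_w(A)-2\delta.$$
The weights sum to $\kappa(\nu)$, which proves Part 1.

**Regular sites.** Call $x\in M(\pi\sigma)$ *regular* in either of the following cases.

- The site $x$ is active and its source $b$ has $\rho_{b|_Q}(\mathbf g)\in I$. Let $\mathcal W_x$ be the set of code words of $b$.
- The site $x$ is inactive, and $w=\sigma|_{x+Q}$ is thermal with $\rho_w(\mathbf g)\in I$. Let $\mathcal W_x=\{w\}$.

Regularity and $\mathcal W_x$ are invariant under switches. Let $\mathcal G$ be the event that some $x\in-Q^\circ$ is regular. Such an $x$ is unique. We claim that
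$$\nu(\mathcal G^c)\le C_d\Theta.\tag{4}$$

By Lemma 6, applied to the law of $\pi\sigma$, there is $x\in M(\pi\sigma)\cap(-Q^\circ)$ except with probability $2\delta+\nu(P)$. Except with probability $9^d\kappa(\nu)$, no occurrence in $\sigma$ has its position in $[-4\ell,4\ell]^d$. In that case $\pi\sigma=\sigma$ on $[-3\ell,3\ell]^d$, so (A3) holds at $x$.

Suppose also that $\rho_{\sigma|_{x+Q}}(\mathbf g)\in I$. If $\sigma|_{x+Q}$ is thermal, then $x$ is inactive and regular. Otherwise $x$ is active with index $0$, and again regular. This proves (4).

In every invariant state, the origin is regular with probability at most $1/|Q|$. We will use this with the following consequence of (3). Let $p(w)\ge0$ be weights, of total mass at most $1/|Q|$, on words that can belong to $\mathcal W_0$. Then
$$\sum_wp(w)\sum_{z\in Q^\circ}\langle w|A_z|w\rangle\le\gamma(A)+2\delta\tag{5}$$
for some $\gamma\in\mathcal K(I)$ independent of $A$. To see this, complete $\sum_w|Q|p(w)\gamma_w$ to a state using any element of $\mathcal K(I)$.

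**Part 2.** Let $f=\Delta\varphi^{-1}(A)$, so that $f(\sigma)=\langle\sigma|U^*AU|\sigma\rangle$. The vector $U|\sigma\rangle$ is a product over the active cubes and the remaining sites. On an active cube it is a superposition of the cores of $b^0,\dots,b^{K-1}$, with amplitudes of modulus $K^{-1/2}$.

If $W$ lies in that cube, the matrix elements of $A$ between different code words vanish by (C3). The terms involving $b^0$ contribute at most $3K^{-1/2}\le\delta$. Therefore
$$f\le\tilde f:=\delta+1_{\mathcal G^c}+\sum_{z\in Q^\circ}\frac{1[-z\text{ regular}]}{|\mathcal W_{-z}|}\sum_{w\in\mathcal W_{-z}}\langle w|A_z|w\rangle.$$
The function $\tilde f$ is invariant under switches, so $\nu(\Delta'A)=\nu(\varphi f)\le\nu(\tilde f)$. Translation invariance, (4) and (5) give Part 2.

**Part 3.** Put $f=\Delta A$. On $\mathcal G$, with regular site $x$, either $\sigma|_{x+Q}\in\mathcal W_x$, or $x$ is active with index $0$. In the second case $\sigma=\pi\sigma$ on $W$. Hence
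$$f\le f\circ\pi+1_{\mathcal G^c}+\sum_{x\in-Q^\circ}1[x\text{ regular},\ \sigma|_{x+Q}\in\mathcal W_x]\,f.$$
The first two terms are invariant under switches, so $\nu'$ and $\nu$ agree on them. The set $W$ meets an occurrence with $\nu$-probability at most $2^d\kappa(\nu)$, so $\nu(f\circ\pi)\le\nu(f)+2^d\kappa(\nu)$. Bound the second term by (4), and the $\nu'$-expectation of the third by (5). ∎

## 5. Proof of Theorem 1

### The construction

Write $\mathfrak A_n=\mathfrak A_{[-n,n]^d}$. We construct QCAs $\alpha_n$, rational classical observables $g_n$, and local densities $h_n$. With
$$\mathbf g_n=(g_n,c_1,\dots,c_m),\qquad\mathbf h_n=(h_n,c_1,\dots,c_m),\qquad\tau^n=\tau^{h_n},$$
they will satisfy
$$\tau^n=\alpha_n\tau^{g_n}\alpha_n^{-1},\qquad\alpha_n(\mathbf g_n)\sim\mathbf h_n,\qquad\alpha_n\tau^{c_i}=\tau^{c_i}\alpha_n.\tag{6}$$

Put $\Delta_n=\alpha_n\Delta\alpha_n^{-1}$. By (6), $\tau^n$ is periodic and fixes the range of $\Delta_n$. Moreover, $\gamma\mapsto\gamma\circ\alpha_n^{-1}$ maps $\mathcal E(\mathbf g_n,\mathbf e)$ onto $\mathcal E(\mathbf h_n,\mathbf e)$, and $\mathcal R(\mathbf g_n)=\mathcal R(\mathbf h_n)$.

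Start with $\alpha_1=\mathrm{id}$ and a rational classical $h_1=g_1$ with $\|g_1-g\|_F<\varepsilon/2$. Put $\varepsilon_0=\varepsilon$ and $T_0=0$. Stage $n$ consists of three choices.

**Time scales.** Choose a period $p_n\ge n$ of $\tau^n$, and choose $T_n\ge\max(np_n,T_{n-1})$. The algebras $\tau^n_t(\mathfrak A_n)$ are supported in a finite set $X$ independent of $t$. For $A\in\mathfrak A_n$, Duhamel's formula gives
$$\|\tau_t^{h'}A-\tau_t^nA\|\le2|t|\,|X|\,\|A\|\,\|h'-h_n\|_F.$$
So we can choose $0<\varepsilon_n\le\varepsilon_{n-1}/2$ such that
$$\|h'-h_n\|_F\le\varepsilon_n\ \Longrightarrow\ \|\tau_t^{h'}A-\tau^n_tA\|\le\|A\|/n\qquad(A\in\mathfrak A_n,\ |t|\le2T_n).\tag{7}$$

**New basis.** Choose a cube $W_n\ni0$ that supports both $\alpha_n^{-1}(\mathfrak A_n)$ and $\alpha_n^{-1}(\mathcal L_{h_n}\mathfrak A_n)$. Let $\eta_n\le1/n$ be given by Lemma 5 for $W_n$ and $\delta=1/n$. Let $J_n$ be the set of centres of closed balls of radius $1/n$ contained in $\mathcal R(\mathbf g_n)$.

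Apply §§3–4 to $\mathbf g_n$, $J_n$, $W_n$, $\delta=1/n$ and $\eta_n$. This yields $Q_n,\Lambda_n,\varphi_n,P_n$. We take $Q_n$, and then $\Lambda_n$, so large that:

- the side $\ell_n$ of $Q_n$ is at least $n$;
- the function $\mathbf G_n(\sigma)=\rho_{\sigma|_{Q_n}}(\mathbf g_n)$ satisfies $\|\alpha_n(\mathbf G_n)-\overline{(\mathbf h_n)}_{Q_n}\|\le1/n$, which is possible by (6);
- Lemma 5 applies to $\Lambda_n$;
- $\alpha_n(\mathfrak A_{\Lambda_n})$ is supported in a cube $\Lambda_n'\supset\Lambda_n$ with $|\Lambda_n'|\le(1+1/n)|\Lambda_n|$.

Set $\alpha_{n+1}=\alpha_n\varphi_n$.

**Perturbation.** Apply Lemma 4 to $g_n$, with $\delta=1/(n+1)$ and a cube that supports $\alpha_{n+1}^{-1}(\mathfrak A_{n+1})$. Choose the resulting $v_n$ so small that $\|\alpha_{n+1}(v_n)\|_F\le\varepsilon_n/2$. Set
$$g_{n+1}=g_n+v_n,\qquad h_{n+1}=h_n+\alpha_{n+1}(v_n).$$

Recall that $\varphi_n$ commutes with the dynamics of each component of $\mathbf g_n$, and that $\varphi_n(\mathbf g_n)\sim\mathbf g_n$. Also $\alpha\mathcal L_v\alpha^{-1}=\mathcal L_{\alpha(v)}$ for any QCA $\alpha$. Hence (6) holds for $n+1$. Lemma 4 gives, for all $n\ge2$,
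$$|\nu(A-\Delta_nA)|\le\|A\|/n\qquad(A\in\mathfrak A_n,\ \nu\in\mathcal S\text{ stationary for }\tau^n).\tag{8}$$

Let $h=\lim h_n$. Then $\|h-h_n\|_F\le\varepsilon_n$ and $\|h-g\|_F<\varepsilon$. Assertion 1 of the theorem holds for each $h_n$ by (6), and passes to the limit by (7).

### The error terms vanish

Fix $\omega$ and $\mathbf e$ as in assertion 2, and put $\mathcal E=\mathcal E(\mathbf h,\mathbf e)$. Each $\tau^n_t$ is a QCA, so upper semicontinuity gives $s(\omega\circ\tau_t)\ge s(\omega)$. If $\omega\in\mathcal E$, the whole orbit therefore lies in $\mathcal E$. From now on assume $\omega\notin\mathcal E$.

At stage $n$ we apply Proposition 9 to $\nu_n=\omega\circ\alpha_n$. We transport the resulting states by $\alpha_n^{-1}$, so that they become convex combinations of ensembles for $\mathbf h_n$. Write $\kappa_n$ for the stage-$n$ value of $\kappa(\nu_n)$.

**Step 1: $\kappa_n\to0$.** Otherwise, Part 1 gives along a subsequence $\kappa\gamma\le\omega$ with $\kappa>0$. Here $\gamma$ is a limit of convex combinations of ensembles for $\mathbf h_n$. Since $\omega$ is extremal, $\gamma=\omega$.

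Thus, for every $n_1$, the state $\omega$ is an extreme point of the closed convex hull of the ensembles for $\mathbf h_n$, $n\ge n_1$. By Milman's converse to the Krein–Milman theorem, it lies in their closure. So $\omega$ is a limit of ensembles for $\mathbf h_{n_j}$ with $n_j\to\infty$, and their charges tend to $\mathbf e$. Lemma 3 gives $\omega\in\mathcal E$, a contradiction.

**Step 2: $\nu_n(P_n)\to0$.** The projection $\Pi_n=\alpha_n(P_n)$ has rank $e^{o(|\Lambda_n'|)}$ in $\mathfrak A_{\Lambda'_n}$, because $\alpha_n$ preserves the normalized trace. If $s(\omega)>0$, then $\omega(\Pi_n)\to0$ by (F2).

If $\omega$ is not stationary, there is a local $A=A^*$ such that $B=\mathcal L_hA$ has $\omega(B)\ne0$. The observables $B_n=\mathcal L_{h_n}A$ converge to $B$ in norm. For large $n$, the observable
$$\alpha_n^{-1}B_n=\mathcal L_{g_n}(\alpha_n^{-1}A)$$
lies in $\mathfrak A_{W_n}$ and has zero diagonal. By Lemma 5,
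$$\|\bar B_{\Lambda_n}\Pi_n\|\le\|B-B_n\|+\|B_n\|/n\to0.$$
By (F1) and Cauchy–Schwarz, $\omega(\bar B_{\Lambda_n}\Pi_n)-\omega(B)\omega(\Pi_n)\to0$. Hence again $\omega(\Pi_n)\to0$.

**Step 3: the charges concentrate.** We have $\|\alpha_n(\mathbf G_n)-\bar{\mathbf h}_{Q_n}\|\to0$. By (F1), $\mathbf G_n\to\mathbf e$ in $\nu_n$-probability. The same norm estimate gives
$$\|(\mathbf G_n)_x-(\mathbf G_n)_y\|\le C|x-y|/\ell_n+o(1),$$
with $C$ independent of $n$.

For each $a>0$, the cube $-Q_n$ has a net of mesh $a\ell_n$ whose size is bounded in $n$. A union bound over such nets shows that
$$\max_{x\in-Q_n}|(\mathbf G_n)_x-\mathbf e|\to0\quad\text{in }\nu_n\text{-probability}.$$

Choose balls $I_n$ that shrink to $\mathbf e$ slowly enough. By Lemma 3, $I_n\subset J_n$ for large $n$. By Steps 1–3, the corresponding errors $\Theta_n$ tend to $0$. By Lemma 3 again, any sequence of transported states from $\mathcal K(I_n)$ has all its limit points in $\mathcal E$.

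### Convergence

**Step 4: time averages.** Let $T\in[T_n,T_{n+1}]$ with $n$ large. Define
$$\bar\omega_T=\frac1T\int_0^T\omega\circ\tau_t\,dt,\qquad\omega'=\frac1T\int_0^T\omega\circ\tau^{n+1}_t\,dt,\qquad\mathsf E_n=\frac1{p_n}\int_0^{p_n}\tau^n_u\,du.$$
Let $A\in\mathfrak A_{n-1}$ with $0\le A\le1$. For $0\le t\le T$ and $0\le u\le p_n$, (7) at stages $n+1$ and $n$ gives
$$\|\tau_{t+u}A-\tau_t^{n+1}\tau_u^nA\|\le2/n.$$
Since $p_n/T\le1/n$, it follows that $\bar\omega_T(A)\le\omega'(\mathsf E_nA)+4/n$.

The state $\omega'\circ\mathsf E_n$ is $\tau^n$-stationary, and $\mathsf E_n\Delta_n=\Delta_n$. So (8) yields
$$\bar\omega_T(A)\le\omega'(\Delta_nA)+5/n.$$

Now $\omega'\circ\Delta_{n+1}=\omega\circ\Delta_{n+1}$. Apply Part 3 of Proposition 9 at stage $n$, with $\nu'=\omega'\circ\alpha_n$. Then apply Part 2 at stage $n-1$. We obtain
$$\omega'(\Delta_nA)\le\omega(\Delta_nA)+\gamma''_T(A)+C_d\Theta_n\le\gamma'_{n-1}(A)+\gamma''_T(A)+C_d(\Theta_{n-1}+\Theta_n).$$

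Consequently, every limit point $\omega_+$ of $\bar\omega_T$ satisfies $\omega_+\le\gamma'+\gamma''$ for some $\gamma',\gamma''\in\mathcal E$. Then $\gamma'+\gamma''=\omega_++\nu$ for some $\nu\in\mathcal S$. By conservation, $\omega_+(\mathbf h)=\mathbf e$, so also $\nu(\mathbf h)=\mathbf e$.

By (F1), $\mathcal E$ is a closed face of $\mathcal S_{\mathbf e}=\{\lambda\in\mathcal S:\lambda(\mathbf h)=\mathbf e\}$. Since $\frac12(\omega_++\nu)\in\mathcal E$, we conclude that $\omega_+\in\mathcal E$.

**Step 5: convergence in density.** Let $\mathcal U$ be an open neighbourhood of $\mathcal E$. Cover the compact set $\mathcal S_{\mathbf e}\setminus\mathcal U$ by finitely many closed convex subsets of $\mathcal S_{\mathbf e}$ that miss $\mathcal E$.

Suppose the orbit spent a positive upper density of time in one of them, say $\mathcal V$. Then some limit point of $\bar\omega_T$ would have the form $a\nu_1+(1-a)\nu_2$, with $a>0$, $\nu_1\in\mathcal V$ and $\nu_2\in\mathcal S_{\mathbf e}$. This contradicts Step 4, because $\mathcal E$ is a face. Theorem 1 is proved. ∎

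**Sharpness for these examples.** By (7), $\tau_{p_n}A\to A$ for all $A$. So a non-stationary state has no ordinary limit as $t\to\infty$.

The exception for stationary states of zero entropy is also needed. A constant configuration has no active sites. Its product state is therefore fixed by every $\alpha_n$, and is stationary for $\tau$. If its charges are interior, it is not an ensemble, because it has zero entropy.

## 6. Arbitrary finite-range Hamiltonians

This section uses the definitions of [1]. Write $\|A\|_\nu^2$ for the symmetrized susceptibility of $A$ in the state $\nu$. In particular, $\|h\|_\nu^2$ is the energy variance per site.

**Proposition 10.** *Let $h=h^*$ be local, $\tau=\tau^h$, and let $\omega$ be pseudolocal with flow $(\omega_s)$. Suppose that the states $\omega_s\circ\tau_{t_k}$ cluster uniformly in $s$ and $k$, for one sequence $(t_k)$. Let $\nu$ be a limit point of $\omega\circ\tau_{t_k}$.*

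1. *The state $\nu$ is weak pseudolocal. If $\omega_s(\tau_{t_k}\mathcal L_hA)\to0$ for all $s$ and all local $A$, then $\nu$ is a weak GGE.*
2. *We have $\|h\|_\nu=\|h\|_\omega$.*

*Proof.* The proof of [1, Thm 6.5] gives, with $C$ independent of $t$,
$$|\omega_{s'}(\tau_tA)-\omega_s(\tau_tA)|\le C\int_s^{s'}\|A\|_{\omega_u\circ\tau_t}\,du.\tag{9}$$
For $t=t_k$ the integrand is uniformly bounded. By Arzelà–Ascoli, along a subsequence, $\omega_s\circ\tau_{t_k}\to\nu_s$ for all $s$, with $\nu_0$ tracial and $\nu_1=\nu$.

The states $\nu_s$ cluster uniformly. By dominated convergence, the susceptibilities converge, they are continuous in $s$, and (9) holds for $\nu_s$. The local observables have a countable basis. So for almost every $s$, the derivative $\dot\nu_s$ exists on all of them and satisfies $|\dot\nu_s(A)|\le C\|A\|_{\nu_s}$.

By the Riesz theorem and [1, Thm 5.7], $\dot\nu_s$ is a pseudolocal charge. Thus $(\nu_s)$ is a pseudolocal flow. Under the extra hypothesis, $\nu_s$ vanishes on every $\mathcal L_hA$, and hence so does $\dot\nu_s$. This proves Part 1.

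For Part 2, fix $t$ and put $H_\Lambda=\sum_{x\in\Lambda}h_x$. Then
$$\tau_tH_\Lambda-H_\Lambda=\int_0^t\tau_u(\mathcal L_hH_\Lambda)\,du.$$
Here $\mathcal L_hH_\Lambda$ is a sum of $o(|\Lambda|)$ translates of finitely many local observables. The states $\omega\circ\tau_u$ cluster uniformly for bounded $u$ [1, Thm 6.3]. So the right side has standard deviation $o(|\Lambda|^{1/2})$ in $\omega$. Hence $\|h\|_{\omega\circ\tau_t}=\|h\|_\omega$. Now take $t=t_k$ and pass to the limit. ∎

Hypotheses (a) and (b) imply those of Part 1 along every sequence $t_k\to\infty$. Part 1 needs clustering along only one sequence, and it replaces (b) by a condition on one-point functions.

Part 2 shows that a thermalizing initial state can satisfy (a) only if its energy variance already has the thermal value. This is a rigorous counterpart of the slow relaxation of fluctuations discussed in [19]. Theorem 1 has no such restriction.
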